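\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\p}{\mathfrak p}
\newcommand{\HH}{\mathcal H}

\begin{document}

\title[Spectral isolation of locally symmetric spaces]{Heat kernel coefficients and spectral isolation of locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact locally symmetric space of noncompact type, of any rank, is isolated by its Laplace spectrum: a Riemannian metric which is $C^1$-close to it and has the same eigenvalues is isometric to it. This includes ball quotients and the other Hermitian examples, with no K\"ahler or curvature assumption on the second metric. The proof combines an estimate from heat kernel coefficients of high order with an injectivity theorem for the geodesic X-ray transform in arbitrary rank.
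\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $d$, and let $0=\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of its Laplacian $\Delta$ on functions. As $t\to0^+$,
\begin{equation}
\sum_j e^{-\lambda_jt}\sim(4\pi t)^{-d/2}\sum_{k\ge0}A_k(g)\,t^k,\qquad A_k(g)=\int_M a_k\,dV,
\end{equation}
where the heat kernel coefficient $a_k$ is a universal polynomial of weight $2k$ in the curvature and its covariant derivatives. Isospectral metrics have the same $A_k$. In particular they have the same volume $A_0$.

Liu and Xu \cite{LX1} gave a graph formula for all $a_k$ on K\"ahler manifolds. They recorded Zelditch's question of whether such information yields inverse spectral results. The natural first cases are the locally symmetric spaces. Tanno \cite{Tan1} showed that the spectrum determines the round sphere when $d\le6$. Recently Liu and Xu \cite{LX2} showed that it determines $\mathbb{CP}^n$ among K\"ahler manifolds for every $n$.

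In noncompact type such uniqueness is false. Vign\'eras \cite{Vig} and Spatzier \cite{Spa} constructed isospectral locally symmetric spaces which are not isometric; see \cite{KMc,PS} for recent work within this class. One asks instead whether $g$ is \emph{spectrally isolated}, that is, whether every nearby isospectral metric is isometric to $g$. For constant curvature the answer is known.

\begin{theorem}[Tanno \cite{Tan2}, Kuwabara \cite{Kuw}, Sharafutdinov \cite{Sha}]
Round spheres, closed flat manifolds and closed real hyperbolic manifolds are spectrally isolated in the $C^\infty$ topology.
\end{theorem}

Gordon, Schueth and Sutton \cite{GSS} proved isolation of bi-invariant metrics among left-invariant ones. In negative curvature, Guillemin--Kazhdan \cite{GK} and Croke--Sharafutdinov \cite{CS} ruled out isospectral deformations. Their arguments, and that of \cite{Sha}, depend on the Anosov property of the geodesic flow, which fails in rank at least two. To our knowledge, even isospectral deformations through arbitrary metrics had not been excluded in higher rank.

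We say that $(M,g)$ is \emph{locally symmetric of noncompact type} if its universal cover is a nonpositively curved symmetric space without Euclidean factor. Our main result is the following.

\begin{theorem}\label{main}
Let $(M,g)$ be a closed locally symmetric space of noncompact type. There is $\varepsilon>0$ such that every smooth metric $g'$ on $M$ which is isospectral to $g$ and satisfies $\|g'-g\|_{C^1}<\varepsilon$ is isometric to $g$.
\end{theorem}

The rank is arbitrary, and both the symmetric space and the lattice may be reducible. A $C^1$ neighborhood of $g$ contains metrics with arbitrarily large curvature of either sign.

The proof rests on a second theorem. For a $1$-form $\xi$, put $(\delta^*\xi)(u,u)=(\nabla_u\xi)(u)$.

\begin{theorem}\label{xray}
Let $(M,g)$ be as in Theorem \ref{main}, and let $h$ be a smooth symmetric $2$-tensor. Suppose that $\int_M\tr h\,dV\le0$ and that $\int_\sigma h(\dot\sigma,\dot\sigma)\ge0$ for every closed geodesic $\sigma$. Then $h=\delta^*\xi$ for a smooth $1$-form $\xi$.
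\end{theorem}

In rank one this follows from \cite{CS} and the positive Liv\v sic theorem \cite{LT}; compare \cite{GL}.

We follow Sharafutdinov's scheme \cite{Sha}. A sequence of isospectral metrics converging to $g$ is rescaled to produce a nonzero tensor $h$, which is then shown to be trivial. In rank one, the $C^\infty$ version of Theorem \ref{main} is close to his work. The general case needs three further steps.
\begin{enumerate}
\item A combination of heat invariants of high order is critical at $g$. It bounds the Sobolev norms of $g'-g$ by the $L^2$ norm (\S\ref{secheat}).
\item Closed geodesics of nearby metrics can be degenerate, and their contributions to the wave trace can cancel. Positivity of the heat kernel still shows that minimal lengths do not decrease (\S\ref{seclength}).
\item The geodesic flow is neutral along flats. We replace Liv\v sic's theorem by a variance estimate, and show that a merely square integrable solution of the transport equation suffices (\S\ref{secxray}).
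\end{enumerate}

\begin{remark}
Theorem \ref{main} is local. We do not decide whether a manifold isospectral to $(M,g)$ but far from it must be locally symmetric, and we do not treat compact or Euclidean factors. The proof uses the leading terms and the naturality of the coefficients $a_k$, but not the graph formula of \cite{LX1}.
\end{remark}

\section{An estimate from heat kernel coefficients}\label{secheat}

Throughout this section $(M,g)$ is as in Theorem \ref{main}, so $\Ric<0$. Norms, traces and covariant derivatives refer to $g$. We write $\|\cdot\|_k$ for the $H^k$ norm and put
$$\beta(h)_l=\nabla^ih_{il}-\tfrac12\nabla_l\tr h.$$
The linearized Ricci tensor and the operator $\beta$ satisfy
\begin{equation}\label{eqlin}
\Ric'(h)=\tfrac12\nabla^*\nabla h+\delta^*\beta(h)+Rm*h,\qquad
\beta(\delta^*\xi)=-\tfrac12(\nabla^*\nabla-\Ric)\xi .
\end{equation}
We use the Gagliardo--Nirenberg inequalities
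\begin{equation}\label{eqGN}
\|\nabla^jh\|_{L^{2k/j}}\le C\|h\|_\infty^{1-j/k}\|h\|_k^{j/k},\qquad 0\le j\le k .
\end{equation}

\begin{lemma}\label{gauge}
Let $g_i$ be smooth metrics with $g_i\to g$ in $C^1$. For large $i$, the metric $g_i$ is isometric to a smooth metric $g+h_i$, where $\|h_i\|_\infty\to0$ and
\begin{equation}\label{eqgauge}
\|\beta(h_i)\|_{k-1}\le C_k\|h_i\|_\infty\|h_i\|_k\qquad(k\ge1).
\end{equation}
\end{lemma}

\begin{proof}
Fix $p>d$. For a small vector field $V\in W^{2,p}$, take the tension field of $\exp V:(M,g')\to(M,g)$ and transport it back to $TM$. This defines a $C^1$ map of $(g',V)\in C^1\times W^{2,p}$ into $L^p$. Its derivative in $V$ at $(g,0)$ is $-(\nabla^*\nabla-\Ric)$, which is invertible.

The implicit function theorem gives harmonic maps $\psi_i:(M,g_i)\to(M,g)$ with $\psi_i\to\mathrm{id}$ in $W^{2,p}\subset C^1$. For large $i$ they are diffeomorphisms, and they are smooth by elliptic regularity. Put $g+h_i=(\psi_i)_*g_i$. Then $\|h_i\|_\infty\to0$, and the identity map $(M,g+h_i)\to(M,g)$ is harmonic. With $h=h_i$ this means
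$$\beta(h)_l=\big(g^{ab}-(g+h)^{ab}\big)\big(\nabla_ah_{bl}-\tfrac12\nabla_lh_{ab}\big).$$
Now \eqref{eqgauge} follows from \eqref{eqGN} and H\"older's inequality.
\end{proof}

The leading terms of $A_k$ were computed by Gilkey \cite{Gil} and Branson--Gilkey--\O rsted \cite{BGO}. For $k\ge3$ and every metric,
\begin{equation}\label{eqlead}
A_k=(-1)^kc_k\int_M\Big((k^2-k-1)|\nabla^{k-2}\Scal|^2+2|\nabla^{k-2}\Ric|^2\Big)dV+\int_MP_k\,dV .
\end{equation}
Here $c_k>0$, and $P_k$ is a sum of contractions of weight $2k$, each with at least three curvature factors.

\begin{lemma}\label{taylor}
Let $k\ge3$, $k>d/2$ and $0\le j\le k$. For smooth $h$ with $\|h\|_\infty\le\frac12$,
$$A_j(g+h)=A_j(g)+\int_M\langle E_j,h\rangle\,dV+Q_j(h)+R_j(h),$$
where $E_j$ is a parallel tensor, $Q_j$ is a quadratic form, and $|R_j(h)|\le C\|h\|_\infty\|h\|_k^2$. Moreover $|Q_j(h)|\le C\|h\|_{k-1}^2$ for $j<k$, and
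\begin{equation}\label{eqQ}
(-1)^kQ_k(h)\ge2c_k\|\nabla^{k-2}\Ric'(h)\|_0^2-C\|h\|_k\|h\|_{k-1}.
\end{equation}
\end{lemma}

\begin{proof}
The integrand of $A_j(g+h)$ is a finite sum of terms $F(x,h)*\nabla^{j_1}h*\cdots*\nabla^{j_m}h$, with $F$ smooth and $\sum j_i\le2j$. Expand $F$ at $h=0$, and collect the constant, linear and quadratic terms.

After integration by parts, the linear part is $\int\langle E_j,h\rangle$, where $E_j$ is a natural tensor of $g$. Its lift to the universal cover is invariant under all isometries, so it is parallel.

The remainder consists of terms of the same form, with $m\ge3$, $j_i\ge0$ and $J=\sum j_i\le2k$. Integration by parts reduces us to the case where all $j_i\le k$. By \eqref{eqGN}, such a term has integral at most $C\|h\|_\infty^{m-J/k}\|h\|_k^{J/k}$. Since $\|h\|_\infty\le C\|h\|_k$, this is at most $C\|h\|_\infty\|h\|_k^2$.

A quadratic term with at most $2k-2$ derivatives of $h$ has integral $O(\|h\|_{k-1}^2)$. This applies to $Q_j$ for $j<k$. It also applies to the quadratic part of $\int P_k$, since at least one curvature factor is not varied there.

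Finally, $\nabla\Ric=0$ for $g$. Hence the quadratic part of the first integral in \eqref{eqlead} is obtained by linearizing $\nabla^{k-2}\Scal$ and $\nabla^{k-2}\Ric$. The latter linearization is $\nabla^{k-2}\Ric'(h)$ plus terms of order less than $k$. This gives \eqref{eqQ}.
\end{proof}

\begin{proposition}\label{limit}
Let $g_i\to g$ in $C^1$, where each $g_i$ is smooth and isospectral to $g$ but not isometric to it. Let $h_i$ be given by Lemma \ref{gauge}. Then $h_i\to0$ in $C^\infty$, and a subsequence of $h_i/\|h_i\|_0$ converges in $C^\infty$ to a tensor $h$ with
$$\|h\|_0=1,\qquad\beta(h)=0,\qquad\int_M\tr h\,dV=0 .$$
\end{proposition}

\begin{proof}
Parallel tensors form a finite dimensional space. So there is $k_0$ such that $E_0,\dots,E_{k_0}$ span all the $E_k$. Fix $k>\max(k_0,2,d/2)$, write $E_k=\sum_{j\le k_0}\theta_jE_j$, and put
\begin{equation}\label{eqB}
\widetilde A_k=A_k-\sum_{j\le k_0}\theta_jA_j .
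\end{equation}
This spectral invariant has zero first variation at $g$. Since $\widetilde A_k(g+h_i)=\widetilde A_k(g)$, Lemma \ref{taylor} gives
$$\|\nabla^{k-2}\Ric'(h_i)\|_0^2\le C\|h_i\|_k\|h_i\|_{k-1}+C\|h_i\|_\infty\|h_i\|_k^2 .$$
On the other hand, \eqref{eqlin}, \eqref{eqgauge} and the elliptic estimate for $\nabla^*\nabla$ give
$$\|h_i\|_k\le C\|\nabla^{k-2}\Ric'(h_i)\|_0+C\|h_i\|_{k-1}+C\|h_i\|_\infty\|h_i\|_k .$$
For large $i$ the terms containing $\|h_i\|_\infty$ can be absorbed, so $\|h_i\|_k\le C\|h_i\|_{k-1}$. By interpolation, $\|h_i\|_k\le C_k\|h_i\|_0$.

This holds for every large $k$ and all $i\ge i(k)$. Thus $h_i\to0$ in $C^\infty$. Since $h_i\ne0$, Rellich's theorem gives the convergent subsequence. By \eqref{eqgauge}, $\beta(h)=0$. Equality of volumes gives $\int\tr h_i=O(\|h_i\|_0^2)$, and so $\int\tr h=0$.
\end{proof}

\section{Lengths of closed geodesics}\label{seclength}

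For a nontrivial free homotopy class $c$, let $\ell_g(c)$ be the least length of a loop in $c$. Suppose that $g$ has nonpositive curvature. Then no closed geodesic is contractible, and every closed geodesic in $c$ has length $\ell_g(c)$. Only finitely many classes have $\ell_g(c)$ below a given bound.

\begin{proposition}\label{length}
Let $(M,g)$ be closed and nonpositively curved. Let $g_i\to g$ in $C^\infty$, with each $g_i$ isospectral to $g$. For each nontrivial class $c$, we have $\ell_{g_i}(c)\ge\ell_g(c)$ for all large $i$.
\end{proposition}

\begin{proof}
Put $L=\ell_g(c)$, and let $\mathcal C$ be the finite set of classes $c'$ with $\ell_g(c')=L$. Choose $0<\eta<L$ so that $L$ is the only length of a closed $g$-geodesic in $[L-\eta,L+\eta]$.

For large $i$, every closed $g_i$-geodesic with length in this interval belongs to a class in $\mathcal C$. Otherwise a sequence of exceptions would converge to a closed $g$-geodesic of length $L$ whose class is not in $\mathcal C$. Also
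$$\ell:=\min_{c'\in\mathcal C}\ell_{g_i}(c')>L-\eta$$
for large $i$. Fix such an $i$ and suppose that $\ell<L$.

By the Poisson relation for $g$ \cite{Cha,DG}, the common wave trace $W(t)=\sum_j\cos(t\sqrt{\lambda_j})$ is smooth on $(L-\eta,L)$. From now on we use the metric $g_i$. Let $w(t,x,y)$ be the kernel of $\cos(t\sqrt\Delta)$ on the universal cover. Let $\Gamma$ be the deck group and $D$ a bounded fundamental domain. For a conjugation invariant set $\Sigma\subset\Gamma$, put
$$W_\Sigma(t)=\int_D\sum_{\gamma\in\Sigma}w(t,x,\gamma x)\,dV(x).$$
The sum is locally finite by finite propagation speed, and it descends to $\mathbb R\times M$. The wave front computation which proves the Poisson relation applies to each of its terms. It shows that $W_\Sigma$ can be singular at $t>0$ only if a closed geodesic of length $t$ has its class, or the inverse class, in $\Sigma$.

Let $\Sigma$ be the union of the classes in $\mathcal C$. Then $W_{\Gamma\setminus\Sigma}$ is smooth on $(L-\eta,L)$, and hence so is $W_\Sigma=W-W_{\Gamma\setminus\Sigma}$. By finite propagation speed, $W_\Sigma=0$ on $(-\ell,\ell)$. Thus $W_\Sigma$ vanishes to infinite order at $\ell$.

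Choose $\delta>0$ with $\ell+2\delta<L$. Let $\chi$ be an even cutoff which equals $1$ for $|t|\le\ell+\delta$ and is supported in $|t|<\ell+2\delta$. Put $G_\tau(t)=(4\pi\tau)^{-1/2}e^{-t^2/4\tau}$. For every $N$,
\begin{equation}\label{equp}
\langle W_\Sigma,\chi G_\tau\rangle=O(\tau^Ne^{-\ell^2/4\tau})\qquad(\tau\to0^+).
\end{equation}

Now $e^{-\tau\Delta}=\int G_\tau(t)\cos(t\sqrt\Delta)\,dt$. Let $r_\tau$ be the cosine transform of $(1-\chi)G_\tau$. For every $N$,
$$\sup_\lambda\,(1+\lambda^2)^N|r_\tau(\lambda)|\le C_Ne^{-(\ell+\delta/2)^2/4\tau}.$$
By elliptic estimates, the kernel of $r_\tau(\sqrt\Delta)$ obeys a bound of the same form on compact sets. Only a finite set $S\subset\Sigma$ has $\operatorname{dist}(x,\gamma x)\le\ell+2\delta$ for some $x\in D$. So, if $H$ is the heat kernel of the universal cover,
$$\langle W_\Sigma,\chi G_\tau\rangle=\sum_{\gamma\in S}\int_DH(x,\gamma x,\tau)\,dV(x)+O\big(e^{-(\ell+\delta/2)^2/4\tau}\big).$$
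Every term of the sum is positive.

Choose $x_0$ and $\gamma_0\in\Sigma$ with $\operatorname{dist}(x_0,\gamma_0x_0)=\ell$, and take $D$ to contain $x_0$ in its interior. The Cheeger--Yau comparison theorem \cite{CY}, with the hyperbolic estimates of \cite{DM}, gives
$$H(x,y,\tau)\ge c\,\tau^{-d/2}e^{-\operatorname{dist}(x,y)^2/4\tau}$$
for $\tau\le1$ and bounded distances. On the ball of radius $\tau$ about $x_0$ we have $\operatorname{dist}(x,\gamma_0x)\le\ell+2\tau$. Therefore $\langle W_\Sigma,\chi G_\tau\rangle\ge c\,\tau^{d/2}e^{-\ell^2/4\tau}$ for small $\tau$. This contradicts \eqref{equp}.
\end{proof}

\section{The X-ray transform in arbitrary rank}\label{secxray}

We now prove Theorem \ref{xray}. By \cite{BE}, $h=h^s+\delta^*\xi$, where $h^s$ and $\xi$ are smooth and $h^s$ is divergence free. We must show that $h^s=0$. Both the hypotheses and this decomposition lift to finite covers.

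So we may assume that $M=\Gamma\backslash G/K$, where $G$ is connected and semisimple, with trivial center and no compact factors. By \cite[Thm.~5.22]{Rag} we may also assume that $G=\prod G_j$ and $\Gamma=\prod\Gamma_j$, where each $\Gamma_j$ is an irreducible lattice in $G_j$.

Let $\mathfrak g=\mathfrak k\oplus\p$ be the Cartan decomposition, and let $S$ be the unit sphere of $\p=\bigoplus\p_j$. Put $Y=\Gamma\backslash G$, with its invariant probability measure, and let $\pi$ be the right regular representation on $L^2(Y)$. The tensor $h$ corresponds to the functions
$$f_u(\Gamma x)=h(x_*u,x_*u),\qquad u\in\p .$$
The map $u\mapsto f_u$ is quadratic and \emph{equivariant}, meaning that $f_{\operatorname{Ad}(k)u}=\pi(k)f_u$ for $k\in K$. Likewise, a $1$-form is an equivariant linear map $\xi$, and $(\delta^*\xi)(u,u)=d\pi(u)\xi(u)$.

For a set $J$ of indices, let $\mathcal L_J\subset L^2(Y)$ consist of the functions which have mean zero in each variable $j\in J$ and do not depend on the other variables. Then $L^2(Y)=\bigoplus_J\mathcal L_J$. Write $u_J$ for the projection of $u$ to $\p_J=\bigoplus_{j\in J}\p_j$. There are $c,C,l>0$ such that
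\begin{equation}\label{eqmix}
|\langle\pi(\exp u)f,f'\rangle|\le Ce^{-c|u_J|}\|f\|_{H^l}\|f'\|_{H^l}
\end{equation}
for all $u\in\p$ and all smooth $f,f'\in\mathcal L_J$. For an irreducible lattice, this is the exponential decay of matrix coefficients \cite[\S2.4]{KM} combined with the strong spectral gap \cite{KS}. For a product, apply that case in the variable $j\in J$ with largest $|u_j|$, to functions with values in a Hilbert space.

Fix a \emph{regular} vector $u\in S$, that is, one whose centralizer $\mathfrak a$ in $\p$ is abelian. Put
$$a_t=\exp(tu),\qquad I_T(y)=\int_0^Tf_u(ya_t)\,dt .$$
Every $u_j$ is nonzero, so the flow $a_t$ on $Y$ is exponentially mixing by \eqref{eqmix}. The centralizer of $u$ in $G$ is $G_0=M_0\exp\mathfrak a$, where $M_0$ is the centralizer of $\mathfrak a$ in $K$. Let $N^+$ and $N^-$ be the subgroups contracted, as $t\to+\infty$, by $n\mapsto a_tna_{-t}$ and by $n\mapsto a_{-t}na_t$ respectively. The product map $N^+\times G_0\times N^-\to G$ is a local diffeomorphism at the identity. Constants in the next two lemmas may depend on $u$.

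The first lemma uses a quantitative form of the closing lemma (cf.\ \cite{KSp}).

\begin{lemma}\label{close}
For all $y\in Y$ and all large $T$, we have $I_T(y)\ge-C\log T$.
\end{lemma}

\begin{proof}
Put $\delta=1/T$ and $y=\Gamma x$. We write $O(\delta)$ for an element of $G$ within distance $C\delta$ of the identity. Apply exponential mixing to bump functions of radius $\delta$ at $ya_T$ and at $y$. This gives $0\le s\le C\log T$, $\gamma\in\Gamma$ and $\epsilon_1,\epsilon_2=O(\delta)$ such that
$$\gamma x=x\,a_T\,\epsilon_1a_s\epsilon_2 .$$
Write $\epsilon_1=n^+bn^-$ with factors $O(\delta)$ in $N^+$, $G_0$ and $N^-$. Put $R=T+s$ and $x_1=x\,a_Tn^+a_{-T}$. Then $\gamma x_1=x_1a_R\epsilon$, where
$$\epsilon=b\,(a_{-s}n^-a_s)\,\epsilon_2\,(a_Tn^+a_{-T})=O(\delta).$$

Consider the map
$$(p,b',q)\mapsto p\,(a_{-R}qa_R)\,b'q^{-1}(a_Rp^{-1}a_{-R})$$
on $N^+\times G_0\times N^-$. As $R\to\infty$, it converges smoothly near the identity to the local diffeomorphism $(p,b',q)\mapsto pb'q^{-1}$. So for large $T$ it takes the value $\epsilon$ at a point with $p,b',q=O(\delta)$. Put $x_2=x_1(a_Rpa_{-R})q$. Direct substitution gives $\gamma x_2=x_2a_Rb'$. Also, for $0\le t\le T$,
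\begin{equation}\label{eqshadow}
x_2a_t=xa_t\,(a_{T-t}n^+a_{t-T})(a_{R-t}pa_{t-R})(a_{-t}qa_t)=xa_t\,O(\delta).
\end{equation}

Write $b'=m\exp v$ with $m\in M_0$, $v\in\mathfrak a$ and $|v|\le C\delta$. Put $u'=u+v/R$. Then $\gamma x_2=x_2\exp(Ru')m$, and $m$ fixes $u'$. Hence $t\mapsto\Gamma x_2\exp(tu')K$, $0\le t\le R$, is a closed geodesic. By hypothesis,
$$\int_0^Rf_{u'}\big(\Gamma x_2\exp(tu')\big)\,dt\ge0 .$$
Since $\exp(tu')=a_t\exp(tv/R)$, it follows from \eqref{eqshadow} that the integrand differs from $f_u(ya_t)$ by at most $C\delta$ on $[0,T]$. The interval $[T,R]$ contributes at most $Cs$. So $I_T(y)\ge-C\delta T-Cs$, as required.
\end{proof}

\begin{lemma}\label{variance}
We have $\int_Yf_u=0$ and $\|I_T\|_{L^2(Y)}^2=o(T)$.
\end{lemma}

\begin{proof}
Integrate Lemma \ref{close} over $Y$ and let $T\to\infty$. This gives $\int_Yf_u\ge0$ for regular $u$, and hence for all $u$. The average of this quantity over $S$ is a positive multiple of $\int_M\tr h\le0$. So $\int_Yf_u=0$. Using Lemma \ref{close} again, we get $\|I_T\|_{L^1}\le C\log T$.

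Write $f=f_u$. We claim that for $t_1\le t_2\le t_3\le t_4$,
\begin{equation}\label{eqfour}
\Big|\int_Y\prod_{i=1}^4f(ya_{t_i})\,dy\Big|\le Ce^{-c\max(t_2-t_1,\;t_4-t_3)} .
\end{equation}
By the symmetry $u\mapsto-u$, it is enough to prove decay in $t=t_2-t_1$. The integral equals $\int f(y)\Psi(ya_t)\,dy$, where
$$\Psi(y)=f(y)f(ya_{t_3-t_2})f(ya_{t_4-t_2}).$$
The derivatives of $\Psi$ along $G_0N^-$ are bounded independently of the $t_i$.

Let $\chi$ be a smooth probability density on $N^+$ supported near the identity, and put $\widetilde\Psi(y)=\int\Psi(yn)\chi(n)\,dn$. For $z\in G$ near the identity, write $zn=n'p$ with $n'\in N^+$ and $p\in G_0N^-$, and use $n'$ as the variable of integration. This shows that $\widetilde\Psi$ has uniformly bounded derivatives in all directions. So $\int f(y)\widetilde\Psi(ya_t)\,dy=O(e^{-ct})$ by exponential mixing. On the other hand,
$$\int f(y)\widetilde\Psi(ya_t)\,dy=\iint f(ya_tn^{-1}a_{-t})\Psi(ya_t)\chi(n)\,dy\,dn .$$
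The right side differs from $\int f(y)\Psi(ya_t)\,dy$ by $O(e^{-ct})$. This proves \eqref{eqfour}.

Integrating \eqref{eqfour} gives $\|I_T\|_{L^4}^4\le CT^2$. By H\"older's inequality,
$$\|I_T\|_{L^2}\le\|I_T\|_{L^1}^{1/3}\|I_T\|_{L^4}^{2/3}\le C(T\log T)^{1/3}=o(T^{1/2}).\qedhere$$
\end{proof}

The next lemma adapts the Fourier argument of Guillemin--Kazhdan \cite{GK} and Paternain--Salo--Uhlmann \cite{PSU}. The Casimir operator lets us dispense with any regularity of the solution.

\begin{lemma}\label{rep}
Let $(\pi,\HH)$ be an irreducible unitary representation of $G$, and let $F:\p\to\HH$ be quadratic and equivariant. Suppose that $\varphi\in L^2(S,\HH)$ is equivariant and that $d\pi(u)\varphi(u)=F(u)$ weakly for almost every $u\in S$. Then $F(u)=d\pi(u)\xi(u)$ for an equivariant linear map $\xi:\p\to\HH$. If $F$ is constant on $S$, then $F=0$.
\end{lemma}

\begin{proof}
Expand $\varphi=\sum\varphi_m$ in spherical harmonics on $S$. Each $\varphi_m$ is equivariant, so its values are $K$-finite and hence smooth vectors. The operator $(X\psi)(u)=d\pi(u)\psi(u)$ splits as $X_++X_-$, where $X_\pm$ changes the degree by $\pm1$. Testing the equation against equivariant harmonics gives
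\begin{equation}\label{eqchain}
X_-\varphi_1=F_0,\qquad X_+\varphi_1+X_-\varphi_3=F_2,\qquad X_+\varphi_{m-2}+X_-\varphi_m=0\quad(m\ge5),
\end{equation}
where $F=F_0+F_2$ on $S$.

From now on $m$ is odd. Put $B_m=(2m+d)\|X_+\varphi_m\|^2$. By \eqref{eqchain}, $(2m+d-4)\|X_-\varphi_m\|^2=B_{m-2}$ for $m\ge5$. Lemma \ref{app} therefore gives, for $m\ge5$,
\begin{equation}\label{eqrec}
B_m=B_{m-2}+\mathcal N_m+\mathcal V_m,\qquad
\mathcal N_m\ge\frac{B_m}{m+1}+\frac{B_{m-2}}{m+d-3}.
\end{equation}
Here $\mathcal N_m$ and $\mathcal V_m$ are nonnegative, $\mathcal N_m-\mathcal V_m=\mu\|\varphi_m\|^2$ for a constant $\mu$, and $\mathcal N_m\le Cm^2\|\varphi_m\|^2$.

Substitute $\mathcal V_m=\mathcal N_m-\mu\|\varphi_m\|^2$ in \eqref{eqrec}. We obtain
$$\frac{m-1}{m+1}B_m\ge\frac{m+d-1}{m+d-3}B_{m-2}-|\mu|\,\|\varphi_m\|^2 .$$
With $z_m=B_m/\big((m+1)(m+d-1)\big)$, this reads
\begin{equation}\label{eqz}
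z_m\ge z_{m-2}-\frac{|\mu|\,\|\varphi_m\|^2}{(m-1)(m+d-1)} .
\end{equation}

Suppose that $B_3>0$. By \eqref{eqrec}, $B_m\ge B_3$, so $z_m\ge cm^{-2}$. The sum of the error terms in \eqref{eqz} over all indices larger than $m$ is $o(m^{-2})$, because $\varphi\in L^2$. Starting \eqref{eqz} at a sufficiently large index, we conclude that $z_m\ge c'>0$ for all large $m$. Then \eqref{eqrec} gives $\mathcal N_m\ge c''m$, and so $\|\varphi_m\|^2\ge c'''/m$ for all large odd $m$. This contradicts $\varphi\in L^2$.

Hence $X_+\varphi_3=0$. By \eqref{eqA1}, $\mathcal N_3=0$, so $X_-\varphi_3=0$. Now \eqref{eqchain} gives $F=X\varphi_1$, and we take $\xi=\varphi_1$. If $F$ is constant on $S$, then $X_+\varphi_1=0$. By \eqref{eqA1} again, $\mathcal N_1=0$, and so $F=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{xray}]
Since $Y$ is compact, each $\mathcal L_J$ is a Hilbert sum of irreducible representations. By Lemma \ref{variance}, $f_u$ has no component in the constants. Let $\HH\subset\mathcal L_J$ be an irreducible summand with $J\ne\emptyset$, and let $F(u)$ be the projection of $f_u$ to $\HH$. The values of $F$ lie in a finite dimensional space of smooth functions.

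For regular $u\in S$, put $\kappa(t)=\langle\pi(a_t)F(u),F(u)\rangle$. By \eqref{eqmix}, $|\kappa(t)|\le Ce^{-c|u_J||t|}$, with $c$ and $C$ independent of $u$. We have
$$\Big\|\int_0^T\pi(a_t)F(u)\,dt\Big\|^2=T\int_{\mathbb R}\kappa(t)\,dt-\int_{\mathbb R}\min(|t|,T)\,\kappa(t)\,dt .$$
The left side is $o(T)$ by Lemma \ref{variance}. So $\int\kappa=0$, and the left side is at most $C|u_J|^{-2}$ for all $T$.

By \eqref{eqmix}, these integrals converge as $T\to\infty$ when paired with smooth vectors. Since they are bounded, the weak limit
\begin{equation}\label{eqphi}
\varphi(u)=-\lim_{T\to\infty}\int_0^T\pi(a_t)F(u)\,dt
\end{equation}
exists. It is measurable and equivariant. It satisfies $d\pi(u)\varphi(u)=F(u)$ weakly, and $\|\varphi(u)\|\le C|u_J|^{-1}$.

If $\dim\p_J\ge3$ or $\p_J=\p$, then $\varphi\in L^2(S,\HH)$. Lemma \ref{rep} gives $F=X\xi$.

It remains to treat the case $J=\{j\}$, $\dim\p_j=2$ and $\p=\p_j\oplus\p'$ with $\p'\ne0$. The other factors of $G$ act trivially on $\HH$, and their maximal compact subgroup fixes no nonzero vector of $\p'$. By equivariance, $F$ has no mixed term:
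$$F(re+u')=r^2F(e)+F(u')$$
for a unit vector $e\in\p_j$ and $u'\in\p'$. Let $u'$ be regular in $\p'$. For every $r>0$, we have shown that the vector $F(re+u')$ has bounded integrals along $\exp(te)$. Using two values of $r$, we see that $F(e)$ and $F(u')$ have this property separately.

For each of them, \eqref{eqphi} gives an equivariant solution on the unit circle of $\p_j$. It has constant norm, so it is square integrable. Apply Lemma \ref{rep} to the group $G_j$. It gives $F(u')=0$, and $F=X\xi$ on $\p_j$. Extending $\xi$ by zero on $\p'$, we again get $F=X\xi$.

Thus every irreducible component of $h$ has the form $\delta^*\xi$ with $\xi$ smooth. The divergence free tensor $h^s$ is orthogonal to all these components, and hence to $h$. Therefore $\|h^s\|_0^2=\langle h^s,h\rangle=0$.
\end{proof}

\section{Proof of the main theorem and examples}

\begin{proof}[Proof of Theorem \ref{main}]
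Suppose that the theorem fails. Then there are smooth metrics $g_i\to g$ in $C^1$ which are isospectral but not isometric to $g$. Let $h_i$ and $h$ be as in Proposition \ref{limit}. The metrics $g+h_i$ are isospectral to $g$ and converge to it in $C^\infty$.

Let $\sigma$ be a closed unit speed $g$-geodesic of length $L$. By Proposition \ref{length}, for large $i$,
$$L\le\int_0^L\sqrt{1+h_i(\dot\sigma,\dot\sigma)}\,dt\le L+\frac12\int_0^Lh_i(\dot\sigma,\dot\sigma)\,dt .$$
Dividing by $\|h_i\|_0$ and passing to the limit, we get $\int_\sigma h(\dot\sigma,\dot\sigma)\ge0$. Since $\int\tr h=0$, Theorem \ref{xray} gives $h=\delta^*\xi$.

Now $\beta(h)=0$ and \eqref{eqlin} give $(\nabla^*\nabla-\Ric)\xi=0$. Since $\Ric<0$, it follows that $\xi=0$. This contradicts $\|h\|_0=1$.
\end{proof}

\begin{corollary}
Let $g_t$, $0\le t\le1$, be a $C^1$-continuous family of smooth isospectral metrics on a closed manifold. If $g_0$ is locally symmetric of noncompact type, then every $g_t$ is isometric to $g_0$.
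\end{corollary}

\begin{proof}
The set of $t$ for which $g_t$ is isometric to $g_0$ is open by Theorem \ref{main}. It is closed by the Arzel\`a--Ascoli and Myers--Steenrod theorems.
\end{proof}

\begin{example}
Suppose that the universal cover is irreducible, for instance $SL_n(\mathbb R)/SO(n)$. Every isometry invariant symmetric $2$-tensor on it is a multiple of $g$. Since $A_k(\lambda g)=\lambda^{d/2-k}A_k(g)$, the invariant \eqref{eqB} is
$$\widetilde A_k=A_k-\Big(1-\frac{2k}{d}\Big)a_k(g)\,A_0,$$
where $a_k(g)$ is the constant value of the local coefficient of $g$. In the Hermitian case this constant is given by the formula of \cite{LX1}.
\end{example}

\begin{example}
Let $M$ be a compact quotient of a bounded symmetric domain of any rank, such as the unit ball of $\mathbb C^n$. By Theorem \ref{main}, an isospectral Riemannian metric which is $C^1$-close to the symmetric one is isometric to it, and in particular is K\"ahler. For ball quotients this is a local counterpart, in negative curvature and in every dimension, of the theorem of \cite{LX2} on $\mathbb{CP}^n$.
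\end{example}

\appendix

\section{Spherical harmonics and the Casimir operator}

We prove the identities used in Lemma \ref{rep}. The first two are representation theoretic forms of the Pestov identity and the gradient estimate for a single spherical harmonic (cf.\ \cite{PSU}).

Let $B$ be the invariant form on $\mathfrak g$ which restricts to $g$ on $\p$. Choose a $B$-orthonormal basis $e_i$ of $\p$ and a $(-B)$-orthonormal basis $Z_a$ of $\mathfrak k$. Put $D_i=d\pi(e_i)$, so that $X=\sum u_iD_i$. Norms are those of $L^2(S,\HH)$.

\begin{lemma}\label{app}
Let $(\pi,\HH)$ be an irreducible unitary representation of $G$. Let $\varphi:\p\to\HH$ be an equivariant harmonic polynomial, homogeneous of degree $m\ge1$. Put
$$\mathcal N=\sum_i\|D_i\varphi\|^2,\qquad\mathcal V=\sum_a\|d\pi(Z_a)\varphi\|^2 .$$
Then
\begin{equation}\label{eqA1}
(2m+d)\|X_+\varphi\|^2=(2m+d-4)\|X_-\varphi\|^2+\mathcal N+\mathcal V,
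\end{equation}
and for $m\ge2$,
\begin{equation}\label{eqA2}
\mathcal N\ge\frac{2m+d}{m+1}\|X_+\varphi\|^2+\frac{2m+d-4}{m+d-3}\|X_-\varphi\|^2 .
\end{equation}
Moreover $\mathcal N-\mathcal V=\mu\|\varphi\|^2$ and $\mathcal N\le Cm^2\|\varphi\|^2$, where $\mu$ and $C$ depend only on $\pi$ and $B$.
\end{lemma}

\begin{proof}
The Casimir operator $\sum D_i^2-\sum d\pi(Z_a)^2$ acts by a scalar $-\mu$. This gives $\mathcal N-\mathcal V=\mu\|\varphi\|^2$. By equivariance, $d\pi(Z_a)\varphi=\partial_{[Z_a,u]}\varphi$ is a derivative along a rotation field of $S$. So $\mathcal V\le Cm^2\|\varphi\|^2$, and the last assertion follows.

For a homogeneous harmonic polynomial $q$ of degree $n\ge1$, we have on $S$
$$u_iq=(u_iq)_++\frac{\partial_iq}{2n+d-2},\qquad\sum_i\|\partial_iq\|^2=n(2n+d-2)\|q\|^2,$$
where $(u_iq)_+$ is harmonic of degree $n+1$.

Put $p_i=D_i\varphi$, $r=X_+\varphi$ and $s=X_-\varphi$. Then $\sum u_ip_i=r+|u|^2s$ and $\sum\partial_ip_i=(2m+d-2)s$. The tuples $(\partial_ir)_i$ and $((u_is)_+)_i$ are orthogonal to each other. Their inner products with $(p_i)_i$ are $(2m+d)\|r\|^2$ and $\|s\|^2$. For $m\ge2$ their squared norms are
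$$(m+1)(2m+d)\|r\|^2\qquad\text{and}\qquad\frac{m+d-3}{2m+d-4}\|s\|^2 .$$
Bessel's inequality gives \eqref{eqA2}.

For \eqref{eqA1}, put $L_{ij}=u_i\partial_j-u_j\partial_i$. We compute $\mathcal W=\sum_{i,j}\langle L_{ij}p_j,p_i\rangle$ in two ways. First,
$$\sum_jL_{ij}p_j=p_i-\partial_ir+(2m+d-4)u_is-|u|^2\partial_is .$$
The last term is orthogonal to $p_i$ on $S$. So
$$\mathcal W=\mathcal N-(2m+d)\|r\|^2+(2m+d-4)\|s\|^2 .$$
Second, write $[e_i,e_j]=\sum_ac_{ij}^aZ_a$. Invariance of $B$ gives $\partial_{[Z_a,u]}=-\frac12\sum_{i,j}c^a_{ij}L_{ij}$. Since $D_i$ is skew-adjoint and $L_{ij}=-L_{ji}$,
$$\mathcal W=-\frac12\sum_{i,j}\langle[D_i,D_j]L_{ij}\varphi,\varphi\rangle=\sum_a\langle d\pi(Z_a)^2\varphi,\varphi\rangle=-\mathcal V .$$
Comparing the two expressions gives \eqref{eqA1}.
\end{proof}

\end{document}
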